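\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{clm}[thm]{Claim}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{define}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{THM}{Theorem}

\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\RM}{\textnormal{RM}}
\newcommand{\dist}{\textnormal{dist}}
\newcommand{\wt}{\textnormal{wt}}
\newcommand{\Tr}{\textnormal{Tr}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\restate}[2]{\medskip\noindent{\bf #1.} {\sl #2}\medskip}

\begin{document}
\title{Optimal list sizes for Reed-Muller codes over small fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
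Fix a finite field $\F_q$ and a degree $d$, and let $\de$ be the normalized minimum distance of the Reed-Muller code of degree $d$ over $\F_q$. A ball of radius $\de-\eps$ contains a number of codewords that is bounded independently of the number $n$ of variables. This was proved by Bhowmick and Lovett [STOC 2015] for prime fields and by Bhattacharyya and Bhowmick for all fields. Both proofs rest on polynomial regularization, and Bhowmick and Lovett asked for an improvement of the resulting Ackermann-type bound.

We prove that the list size is $O_{q,d}(\eps^{-\kappa})$, where $\kappa=\lceil d/(q-1)\rceil$ if $d>q/2$ and $\kappa=2$ otherwise. The exponent is optimal whenever $d>q/2$, whenever $d\le 2$, and whenever $q$ is large in terms of $d$. Over $\F_2$ the list size is $\Theta_d(\eps^{-d})$ for $d\ge2$, which improves the exponent $8d$ of Gopalan, Klivans and Zuckerman [STOC 2008].

We also show that at radius $\de$, and for a constant distance beyond it, the list size is $\Theta_{q,d}(q^{n\lceil d/(q-1)\rceil})$.

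The proofs use no higher-order Fourier analysis. We show that a constant fraction of any list is obtained from a single polynomial of degree $d$ by substituting linear forms for a few of its variables, and we count the substitutions with Parseval's identity.
\end{abstract}

\section{Introduction}

In \emph{list decoding}, which goes back to Elias \cite{Elias} and Wozencraft \cite{Woz}, the decoder must report every codeword within a given distance of the received word. Two questions govern its usefulness. How large can the distance be before the lists become unbounded? How fast do the lists grow as that distance is approached? For Reed-Muller codes of fixed degree over a fixed field, the answer to the first question is known. This paper is about the second.

Let $\F=\F_q$ and $d\ge 1$. The codewords of the Reed-Muller code $\RM_\F(n,d)$ form the space $\calP_d(\F^n)$ of functions $\F^n\to\F$ of degree at most $d$. For an integer $e=a(q-1)+b$ with $a\ge0$ and $0\le b<q-1$, put
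$$\de(e)=q^{-a}\left(1-\frac bq\right).$$
Then $\de(d)$ is the normalized minimum distance of the code, as soon as $n(q-1)\ge d$. With $\dist$ denoting normalized Hamming distance, the list around $g:\F^n\to\F$ and the worst-case list size are
$$\calL(g,\eta)=\{P\in\calP_d(\F^n):\dist(P,g)\le\eta\},\qquad \ell_\F(n,d,\eta)=\max_g|\calL(g,\eta)|.$$

\subsection{Previous Work}

For $d=1$, the list size at radius $\de(d)-\eps$ is $O(\eps^{-2})$ \cite{GL,GRS}. Gopalan, Klivans and Zuckerman \cite{GKZ08} proved the bound $O(\eps^{-8d})$ over $\F_2$. They also treated degrees divisible by $q-1$, and conjectured that $\ell_\F(n,d,\de(d)-\eps)$ is bounded independently of $n$ for all $q$ and $d$. Gopalan \cite{Gopalan10} settled $d=2$, with a bound polynomial in $1/\eps$.

Bhowmick and Lovett \cite{BL14} proved the conjecture for prime fields, and Bhattacharyya and Bhowmick \cite{BB15} extended their proof to all finite fields. These arguments regularize a family of polynomials whose size depends on $\eps$. The bound in \cite{BL14} is of Ackermann type, and improving it is listed there as an open problem. For growing prime fields, Bhowmick and Lovett \cite{BL15} obtained list size $q^{c(d,s)}$ at radius $\de(d)-q^{-s}$. The function $c(d,s)$ again comes from regularization, so this does not give a polynomial dependence on $1/\eps$. We know of no earlier polynomial bound even for cubics over $\F_5$.

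Larger radii were studied by Kaufman, Lovett and Porat \cite{KLP12} over $\F_2$, and in \cite{BL14} over prime fields. At radius $\de(d)$ these works bound the list size by $\exp(O(n))$.

\subsection{Our Results}

Throughout the paper we write
$$\de=\de(d),\qquad r=\left\lceil\frac d{q-1}\right\rceil,\qquad \kappa=\begin{cases}r&\text{if }d>q/2,\\ 2&\text{if }d\le q/2.\end{cases}$$
Our main result is a polynomial bound for every field and every degree.

\begin{THM}\label{THM:main}
Let $\F=\F_q$ be any finite field and let $d\ge1$. For all $n\ge1$ and $0<\eps\le\de$,
$$\ell_\F(n,d,\de-\eps)\le C_{q,d}\,\eps^{-\kappa}.$$
\end{THM}

In particular, the exponent is at most $2$ for all $d<q$. The same proof determines the list size at the minimum distance and slightly beyond it.

\begin{THM}\label{THM:main2}
There is $\gamma=\gamma(q,d)>0$ such that for all $n\ge1$ and $\de\le\eta\le\de+\gamma$,
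$$\ell_\F(n,d,\eta)=\Theta_{q,d}(q^{rn}).$$
\end{THM}

We turn to lower bounds. Say that $(q,d)$ \emph{splits} if some univariate polynomial of degree $d$ over $\F_q$ takes each of two distinct values at $d$ points of $\F_q$. This forces $d\le q/2$.

\begin{THM}\label{THM:lower}
There is $c_{q,d}>0$ such that for all $n\ge1$ and $0<\eps\le\de$:
\begin{enumerate}
\item[(a)] $\ell_\F(n,d,\de-\eps)\ge c_{q,d}\min(\eps^{-r},q^{rn})$;
\item[(b)] if $(q,d)$ splits, then $\ell_\F(n,d,\de-\eps)\ge c_{q,d}\min(\eps^{-2},q^{n})$.
\end{enumerate}
\end{THM}

Together, the three theorems show that if $d>q/2$ or $(q,d)$ splits, then
$$\ell_\F(n,d,\de-\eps)=\Theta_{q,d}\big(\min(\eps^{-\kappa},q^{rn})\big)\qquad\text{for all $n\ge1$ and }0<\eps\le\de.$$

\begin{remark}[Range of optimality]
Let $d\le q/2$. Then $(q,d)$ splits in each of the following cases.
\begin{itemize}
\item $d\mid q$: take the monic polynomial whose roots form an additive subgroup of order $d$.
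\item $d\mid q-1$: take $t^d$.
\item $\binom qd>q^{d-1}$: by pigeonhole, two of the polynomials $\prod_{a\in S}(t-a)$ with $|S|=d$ differ only in their constant terms.
\end{itemize}
So the exponent $\kappa$ is optimal for all $d$ when $q\le7$, for all $q$ when $d\le2$, and for all but finitely many $q$ for each $d$. In the remaining cases we show only that the optimal exponent lies in $[1,2]$. The constant $C_{q,d}$ is very large, and we have not tried to optimize it.
\end{remark}

\subsection{Proof overview}

A \emph{template} is a polynomial $F(x,\xi)$ of total degree at most $d$ in $x\in\F^n$ and in a few \emph{parameters} $\xi\in\F^s$. Its \emph{instances} are the codewords $F(x,L(x))$, where $L:\F^n\to\F^s$ is linear. The upper bounds come from the following structural statement, in which $\eps$ does not appear.

\restate{Lemma \ref{lem:structure} (abridged)}{There are $\gamma,\alpha>0$, depending only on $q$ and $d$, such that for every $g$ and every $\calL\subseteq\calL(g,\de+\gamma)$, at least $\alpha|\calL|$ members of $\calL$ are instances of one template with at most $r$ parameters.}

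\paragraph{Stability.} Claim 4.2 of \cite{BL14} says that a template which depends on $\xi$ is at distance at least $\de$ from every function of $x$ alone. In Section~\ref{sec:stab} we show that if the distance is close to $\de$, then the template depends on at most $r$ linear forms in $\xi$.

\paragraph{The list is rigid.} As in \cite{BL14}, weak regularity replaces $g$ by a function of a few polynomials, but here we need it only with constant accuracy. We do not regularize these polynomials. Instead we use a theorem of Cohen and Tal \cite{CT15} to partition a random affine subspace into flats on which they are constant. By stability, every member of the list is invariant along some direction of a constant fraction of these flats. This yields a property that we call rigidity, and it is inherited by derivatives (Section~\ref{sec:rigid}).

\paragraph{Rigid families come from templates.} A constant fraction of a rigid family becomes biased after we subtract one fixed function and a varying linear form. By a lemma of Bogdanov and Viola \cite{BV}, a biased function is approximately determined by a few of its derivatives. (Derivatives were used for list decoding in this way in \cite{KLP12}.) Induction on the degree gives an approximate template, and a low degree test makes it exact (Section~\ref{sec:templates}).

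\paragraph{Counting instances.} If an instance is closer to $g$ than its template is, then some combination of the coordinates of $L$ is a large Fourier frequency of a fixed function. Parseval's identity bounds the number of such frequencies. Gopalan \cite{Gopalan10} used a Fourier argument of this kind for polynomials in a few linear forms. This step is the only place where $\eps$ enters (Section~\ref{sec:proof}).

\section{Preliminaries}

\subsection{Notation}

Let $p$ be the characteristic of $\F$ and let $\Tr:\F\to\F_p$ be the trace. Implied constants may depend on $q$, on $d$ and on any subscripts, but never on $n$, $g$ or $\eps$. Random variables are uniform and independent unless we say otherwise. We write $\wt(f)=\Pr_x[f(x)\ne0]$ and $D_af(x)=f(x+a)-f(x)$. An \emph{$s$-flat} is an affine subspace of dimension $s$. A function $f$ is \emph{invariant} under a subspace $U$ if $D_uf=0$ for all $u\in U$. Subspaces and linear maps are always over $\F$.

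\subsection{Polynomials}

The degree of a function $\F^N\to\F$ is the total degree of its reduced polynomial, the one with all individual degrees at most $q-1$. Affine substitutions do not increase the degree, and any $e+1$ derivatives annihilate a function of degree at most $e$. Call a function \emph{$e$-minimal} if it has degree at most $e$ and weight exactly $\de(e)$.

\begin{thm}[see \cite{DGM}]\label{thm:dgm}
A nonzero function $R:\F^N\to\F$ of degree at most $e$ has weight at least $\de(e)$. Let $e=(s-1)(q-1)+b$ with $s\ge 1$ and $1\le b\le q-1$. Then $R$ is $e$-minimal if and only if $N\ge s$ and, in some affine coordinates $y_1,\ldots,y_N$,
$$R=\pi(y_s)\prod_{i<s}(1-y_i^{q-1}),$$
where $\pi$ has degree $b$ and has $b$ distinct roots in $\F$.
\end{thm}

The function $\de(e)$ is decreasing, and $\de(e)$ is an integer multiple of $q^{-\lceil e/(q-1)\rceil}$. Multiplying minimal functions in disjoint sets of variables shows that
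\begin{equation}\label{eq:supermult}
\de(e)\de(e')\ge\de(e+e').
\end{equation}

We need the soundness of the low degree test only in qualitative form.

\begin{thm}[Kaufman and Ron \cite{KR06}]\label{thm:test}
For every $\tau>0$ there are $k\in\N$ and $\eta_0>0$, depending only on $q,d,\tau$, with the following property. If $G:\F^N\to\F$ has distance more than $\tau$ from $\calP_d(\F^N)$, then with probability at least $\eta_0$ over $z_0,\ldots,z_k\in\F^N$, the function $t\mapsto G(z_0+t_1z_1+\cdots+t_kz_k)$ on $\F^k$ has degree greater than $d$.
\end{thm}

\subsection{Weak Regularity and Flats}

The next lemma is Corollary 3.3 of \cite{BL14}, applied to the family $\calP_d(\F^n)$. That corollary, a variant of the Frieze-Kannan lemma \cite{FK99}, is proved for functions between arbitrary finite sets, so $q$ need not be prime.

\begin{lem}[\cite{BL14}]\label{lem:weakreg}
For $g:\F^n\to\F$ and $\eta>0$ there are $h_1,\ldots,h_t\in\calP_d(\F^n)$, with $t\le\eta^{-2}$, such that every $P\in\calP_d(\F^n)$ satisfies $\dist(P,\Gamma_P(h_1,\ldots,h_t))\le\dist(P,g)+\eta$ for some $\Gamma_P:\F^t\to\F$.
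\end{lem}

The following is a qualitative form of a theorem of Cohen and Tal. We include the short proof.

\begin{lem}[\cite{CT15}]\label{lem:tiling}
For all $e\ge0$ and $t,s\ge1$ there is $K=K(e,t,s)$ such that, given at most $t$ polynomials of degree at most $e$ on $\F^K$, one can partition $\F^K$ into $s$-flats on each of which all of them are constant.
\end{lem}

\begin{proof}
For $e=0$ take $K=s$. For $e\ge1$ let $K'=K(e-1,t,s)$ and $K=K'+te(K')^e$. Let $H_1,H_2,\ldots$ be the homogeneous parts of degree $e$ of the given polynomials. We find independent vectors $u_1,\ldots,u_{K'}$ such that every $H_i(\sum_j z_ju_j)$ is the zero polynomial in $z$.

Suppose that $u_1,\ldots,u_j$ have been found, with $0\le j<K'$, and look for $u_{j+1}$ in a complement of their span. The new conditions are at most $t(K')^e$ homogeneous equations in $u_{j+1}$, with degrees between $1$ and $e$. The sum of these degrees is less than $K-j$, so the Chevalley-Warning theorem provides a nonzero solution.

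On each coset of the span of $u_1,\ldots,u_{K'}$ the given polynomials have degree at most $e-1$. Partition each coset by induction.
\end{proof}

\subsection{Patterns and Templates}

\begin{define}[Pattern, template]
A \emph{pattern} with $s\ge0$ parameters is a function $G:\F^n\times\F^s\to\F$. Its \emph{instances} are the functions $G_L(x)=G(x,L(x))$, for linear maps $L:\F^n\to\F^s$. A \emph{template} is a pattern of total degree at most $d$. For $g:\F^n\to\F$ put $\Delta(G,g)=\Pr_{x,\xi}[G(x,\xi)\ne g(x)]$.
\end{define}

A \emph{pin} is a pair $(\lambda,\sigma)$, where $\lambda\in\F^s\setminus\{0\}$ and $\sigma$ is a linear form on $\F^n$. A linear map $L$ \emph{obeys} the pin if $\lambda\cdot L=\sigma$. To \emph{pin} a function $G$ on $\F^n\times\F^s$, choose linear coordinates on $\F^s$ in which $\lambda\cdot\xi=\xi_s$, and pass to
$$G'(x,\xi_1,\ldots,\xi_{s-1})=G(x,\xi_1,\ldots,\xi_{s-1},\sigma(x)).$$
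If $L$ obeys the pin, then $G_L=G'_{L'}$, where $L'$ consists of the first $s-1$ coordinates of $L$. Pinning a template gives a template. Each $G'(x,\cdot)$ is the restriction of $G(x,\cdot)$ to an affine hyperplane.

\begin{lem}[Pinning]\label{lem:pin}
Let $\Psi:\F^n\times\F^s\to[-1,1]$ vanish outside $B\times\F^s$, where $B\subseteq\F^n$ has density $\beta$, and let $\eta>0$. There is a set of at most $q^{2s}\beta/\eta^2$ pins such that every linear $L$ with
$$\big|\E_x\Psi(x,L(x))-\E_{x,\xi}\Psi(x,\xi)\big|\ge\eta$$
obeys one of them.
\end{lem}

\begin{proof}
Fix a nontrivial additive character $\chi$ of $\F$ and expand $\Psi(x,\xi)=\sum_{\lambda,\sigma}\widehat\Psi(\lambda,\sigma)\chi(\lambda\cdot\xi-\sigma(x))$. Then $\E_x\Psi(x,L(x))=\sum_\lambda\widehat\Psi(\lambda,\lambda\cdot L)$, and the term $\lambda=0$ is the mean of $\Psi$. So $|\widehat\Psi(\lambda,\lambda\cdot L)|\ge\eta q^{-s}$ for some $\lambda\ne0$. By Parseval's identity $\sum|\widehat\Psi|^2\le\beta$, so at most $q^{2s}\beta/\eta^2$ coefficients are this large.
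\end{proof}

\section{Stability of the Schwartz-Zippel Bound}\label{sec:stab}

For $s\ge0$ define
$$\gamma_s=q^{-s}\de(dq^{s+1}),\qquad \gamma'_s=\min(\gamma_s,\de\gamma_{r+1}).$$
Both sequences are nonincreasing. For $s\ge1$ we have $\gamma_s\le\de/q$ and $\gamma_s\le q^{-2}$. The first assertion of the next lemma is Claim 4.2 of \cite{BL14}, over a general field.

\begin{lem}[Stability]\label{lem:stab}
Let $F$ be a template with $s$ parameters whose degree in $\xi$ is $m\ge1$, and let $g:\F^n\to\F$. Then $\Delta(F,g)\ge\de$. If $\Delta(F,g)<\de+\gamma_s$, then the following hold.
\begin{enumerate}
\item[(i)] The part of $F$ of degree $m$ in $\xi$ has the form $c(x)\tau(\xi)$, where $c\ne0$, $\deg c\le d-m$ and $\de(m)\wt(c)\le\Delta(F,g)$.
\item[(ii)] $F(x,\xi)=g_0(x)+R_x(\xi)$ for some $g_0:\F^n\to\F$, where $R_x$ is $m$-minimal if $c(x)\ne0$, and $R_x=0$ otherwise.
\item[(iii)] There is a subspace of $\F^s$, of codimension $\lceil m/(q-1)\rceil\le r$, under which every $F(x,\cdot)$ is invariant.
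\end{enumerate}
\end{lem}

\begin{proof}
Write $F=\sum_\alpha c_\alpha(x)\xi^\alpha$ in reduced form, so that $\deg c_\alpha\le d-|\alpha|$. Let $X$ be the union of the supports of the $c_\alpha$ with $|\alpha|=m$, and let $\mu$ be its density. Then $\mu\ge\de(d-m)$.

Call $x\in X$ \emph{bad} if $F(x,\cdot)$ is not a constant plus an $m$-minimal function. Call $x\notin X$ bad if $F(x,\cdot)$ is not constant. Let $\mu'$ be the density of bad points. The weight of $F(x,\cdot)-g(x)$ is at least $\de(m)$ for $x\in X$. This weight and $\de(m)$ are both multiples of $q^{-s}$. Hence, by \eqref{eq:supermult},
\begin{equation}\label{eq:stab}
\Delta(F,g)\ge\de(m)\mu+q^{-s}\mu'\ge\de+q^{-s}\mu'.
\end{equation}
This proves the first assertion. From now on assume that $\Delta(F,g)<\de+\gamma_s$.

By \eqref{eq:stab}, $\mu'<\de(dq^{s+1})$. Whether $x$ is bad is determined by the $q^s$ values $F(x,\xi)$, each of which has degree at most $d$ in $x$. So the indicator of the bad points has degree at most $d(q-1)q^s$. By Theorem~\ref{thm:dgm} it is zero, and there are no bad points.

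Suppose that two of the $c_\alpha$ with $|\alpha|=m$ are linearly independent. Up to scalars they have $q+1$ nonzero linear combinations, each of weight at least $\de(d-m)$. At any point at most $q$ of these combinations are nonzero, so $\mu\ge(1+1/q)\de(d-m)$. Then \eqref{eq:stab} gives $\Delta(F,g)\ge\de+\de/q$, a contradiction. So these $c_\alpha$ are multiples of one function $c$, whose support is $X$. This proves (i) and (ii).

For (iii), let $s'=\lceil m/(q-1)\rceil$. For $x\in X$, write $R_x$ as in Theorem~\ref{thm:dgm}, and let $U_x$ be the common kernel of the linear parts of $y_1,\ldots,y_{s'}$. Then $R_x$ is invariant under $U_x$, and its restriction to any complement of $U_x$ has degree $m$. Suppose that $x,x'\in X$ and $v\in U_{x'}\setminus U_x$. Choose a complement $W$ of $U_x$ containing $v$. The restriction of $R_{x'}$ to $W$ is invariant under $\F v$, so its degree is at most $(s'-1)(q-1)<m$. The restriction of $R_x$ has degree $m$. This is impossible, since $R_x/c(x)-R_{x'}/c(x')$ has degree less than $m$ by (i). So all the $U_x$ coincide.
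\end{proof}

It is well known that there is a gap above the minimum weight. The form that we need follows quickly from the lemma.

\begin{lem}\label{lem:gap}
Let $0\le e\le d$. A nonzero function $c$ of degree at most $e$ with $\wt(c)<\de(e)+\gamma_{r+1}$ is $e$-minimal.
\end{lem}

\begin{proof}
Let $U$ be the largest subspace under which $c$ is invariant. Suppose that $w_1,\ldots,w_{r+1}$ are independent modulo $U$, so that in particular $e\ge1$. Apply Lemma~\ref{lem:stab}, with $e$ in place of $d$, to $F(x,\xi)=c(x+\sum_i\xi_iw_i)$ and $g=0$. This is allowed because $\Delta(F,0)=\wt(c)$, and lowering $d$ only increases $\gamma_{r+1}$. Part (iii) puts a nontrivial combination of the $w_i$ in $U$, a contradiction. So $U$ has codimension at most $r$. Then $\wt(c)$ and $\de(e)$ are both multiples of $q^{-r}>\gamma_{r+1}$, and must be equal.
\end{proof}

\begin{define}[Tight template]
A template $F$ with $s$ parameters and degree $m$ in $\xi$ is \emph{tight} for $g$ if $s=0$, or if $\Delta(F,g)<\de+\gamma'_s$ and $s=\lceil m/(q-1)\rceil$.
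\end{define}

A tight template has at most $r$ parameters. To obtain the optimal exponent we will need to know that the function $g_0$ in Lemma~\ref{lem:stab} is a codeword.

\begin{lem}\label{lem:center}
Let $F$ be tight for $g$, with $s\ge1$ parameters. If $s\ge2$, or if $q/2<d\le q-1$, then $\deg g_0\le d$. In the second case we also have $s=1$ and $m=d$.
\end{lem}

\begin{proof}
We use the notation of Lemma~\ref{lem:stab}.

\paragraph{Case 1: $s\ge2$.} By (i) and \eqref{eq:supermult}, $\wt(c)<(\de+\de\gamma_{r+1})/\de(m)\le\de(d-m)+\gamma_{r+1}$. So $c$ is $(d-m)$-minimal by Lemma~\ref{lem:gap}.

Put $j=s(q-1)-m$, so that $0\le j\le q-2$. For $x\in X$, Theorem~\ref{thm:dgm} shows that $R_x$ is supported on $j+1$ points of a line $\{y_x+tv_x:t\in\F\}$. On that line it is a polynomial in $t$ of degree $q-1-j$, with some leading coefficient $a_x\ne0$.

Write $\langle f,f'\rangle=\sum_{\xi\in\F^s}f(\xi)f'(\xi)$. This sum vanishes whenever $\deg f+\deg f'<s(q-1)$. Hence, for every linear form $\lambda$ on $\F^s$ and every $x\in X$,
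\begin{equation}\label{eq:moment}
c(x)\langle\tau,\lambda^j\rangle=\langle R_x,\lambda^j\rangle=-a_x\lambda(v_x)^j,
\end{equation}
where zeroth powers are $1$. The second equality is obtained by summing along the line.

Fix $x_0\in X$. Choose nonzero linear forms $\lambda,\lambda'$ with $\lambda(v_{x_0})=1$ and $\lambda'(v_{x_0})=0$. By \eqref{eq:moment}, $a:=\langle\tau,\lambda^j\rangle\ne0$. For every $x\in X$, the form $\lambda'$ takes a single value $e(x)$ on the support of $R_x$. Indeed, if $j=0$ the support is one point. If $j\ge1$, then \eqref{eq:moment} at $x_0$ gives $\langle\tau,(\lambda')^j\rangle=0$, and \eqref{eq:moment} at $x$ then gives $\lambda'(v_x)=0$.

Now let $c'(x)=\langle F(x,\cdot),\lambda'\lambda^j\rangle$. Only monomials $\xi^\alpha$ with $|\alpha|\ge m-1$ contribute, so $\deg c'\le d-m+1$. Since $j+1<s(q-1)$, the term $g_0(x)$ contributes nothing. Thus $c'(x)=a\,c(x)e(x)$ for $x\in X$, and $c'(x)=0$ for $x\notin X$.

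By Theorem~\ref{thm:dgm}, in suitable affine coordinates $c$ is a constant times a product of $d-m$ distinct factors of the form $y_i-u$ with $u\in\F$. The reduced polynomial of $c'$ vanishes on each of the hyperplanes $y_i=u$, so it is divisible by each factor, and hence by $c$. The quotient has degree at most $1$. Therefore $e$ extends to an affine function on $\F^n$. Choose $w\in\F^s$ with $\lambda'(w)=1$. For every $x$, the point $(e(x)+1)w$ lies outside the support of $R_x$. So $g_0(x)=F(x,(e(x)+1)w)$, which has degree at most $d$.

\paragraph{Case 2: $q/2<d\le q-1$.} Here $s=1$. If $m<d$, then (i) gives
$$\Delta(F,g)\ge\de(m)\de(d-m)=\de+\frac{m(d-m)}{q^2}\ge\de+\gamma_1,$$
contrary to tightness. So $m=d$, and we may take $\tau=\xi^d$ and $c$ a nonzero constant. Each $R_x$ has $d$ distinct roots in $\F$. Let $Q_x\in\F[\xi]$ be the monic polynomial of degree $q-d$ that vanishes at the other elements of $\F$. Then $Q_xR_x=c(\xi^q-\xi)$, and so
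$$c\xi^q=Q_x(\xi)F(x,\xi)+\big(c\xi-g_0(x)Q_x(\xi)\big)\qquad\text{in }\F[\xi].$$
Since $1\le q-d<d$, the last bracket is the remainder of $c\xi^q$ modulo $F(x,\cdot)$.

We can carry out this long division in $\F[x][\xi]$, because $F$ has constant leading coefficient in $\xi$. As $F$ has total degree $d$, no step produces a term of total degree above $q$. So the coefficient of $\xi^{q-d}$ in the remainder has degree at most $d$ in $x$. Up to an additive constant, this coefficient is $-g_0(x)$.
\end{proof}

\section{Rigidity of the List}\label{sec:rigid}

\begin{define}[Rigid family]
Let $0<\theta\le1$ and $M:\N\to\N$. A family $(f_i)_{i\in I}$ of functions $\F^n\to\F$, with repetitions allowed, is \emph{$(\theta,M)$-rigid} if the following holds. For every $k$ and every $S\subseteq\F^n$ with $|S|\le k$, there is a distribution $\nu_S$ on $\F^n\times\F^n$ that gives each pair mass at most $M(k)q^{-2n}$ and satisfies
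$$\Pr_{(x,v)\sim\nu_S}\big[f_i(x+u+v)=f_i(x+u)\text{ for all }u\in S\big]\ge\theta\qquad\text{for every }i\in I.$$
\end{define}

It is essential that $\theta$ does not depend on $k$. Rigidity is preserved by passing to a subfamily, and by composing all the $f_i$ with a map $\F\to\F$. Moreover, for each $a\in\F^n$ the family $(D_af_i)_{i\in I}$ is $(\theta,M')$-rigid with $M'(k)=M(2k)$, as one sees by using $\nu_{S\cup(S+a)}$.

\begin{lem}\label{lem:rigid}
There are $\theta$ and $M$, depending only on $q$ and $d$, such that $\calL(g,\de+\gamma_{r+1}/4)$ is $(\theta,M)$-rigid for every $g:\F^n\to\F$.
\end{lem}

\begin{proof}
Write $\eta=\gamma_{r+1}$. Lemma~\ref{lem:weakreg} with accuracy $\eta/4$ gives $h_1,\ldots,h_t$, with $t\le16/\eta^2$. For each $P$ in the list it gives a function $g_P$ of $h_1,\ldots,h_t$ with $\dist(P,g_P)\le\de+\eta/2$.

Let $|S|\le k$, let $A$ be the span of $S$, and let $K=K(d,\lceil16/\eta^2\rceil q^k,r+1)$ be as in Lemma~\ref{lem:tiling}. Define $\nu_S$ by the following experiment.
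\begin{enumerate}
\item Choose a random point $x_0\in\F^n$ and a random linear map $W:\F^K\to\F^n$. Put $\phi(y)=x_0+Wy$.
\item Partition $\F^K$ into $(r+1)$-flats on which all the polynomials $y\mapsto h_i(\phi(y)+u)$, for $i\le t$ and $u\in A$, are constant. The partition is a function of $\phi$.
\item Choose $z\in\F^K$ at random and let $T$ be the flat containing it. Choose $z'$ at random among the nonzero vectors parallel to $T$.
\item Output $(x,v)=(\phi(z),Wz')$.
\end{enumerate}
For fixed $z$ and fixed $z'\ne0$, the pair $(\phi(z),Wz')$ is uniform. A union bound over $(z,z')$ shows that each pair has mass at most $q^{2K}q^{-2n}$. So we may take $M(k)=q^{2K}$.

Fix $P$ in the list, and define
$$\Delta_{\phi,T}=\Pr_{u\in A,\,y\in T}\big[P(\phi(y)+u)\ne g_P(\phi(y)+u)\big].$$
Given $\phi$, a random point of the random flat $T$ is uniform in $\F^K$. Hence $\E[\Delta_{\phi,T}]=\dist(P,g_P)\le\de+\eta/2$. By Markov's inequality,
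$$\Pr[\Delta_{\phi,T}<\de+\eta]\ge\frac{\eta/2}{\de+\eta}\ge\frac\eta4.$$

Suppose that $\Delta_{\phi,T}<\de+\eta$. After identifying $T$ with $\F^{r+1}$, the function $(u,y)\mapsto P(\phi(y)+u)$ on $A\times T$ is a template with $r+1$ parameters. The function $g_P(\phi(y)+u)$ depends only on $u$. So the template is invariant along some nonzero direction of $T$: this is trivial if it does not depend on $y$, and otherwise it is Lemma~\ref{lem:stab}(iii). With probability at least $q^{-(r+1)}$ the vector $z'$ is such a direction, and then $P(x+u+v)=P(x+u)$ for all $u\in A$. So we may take $\theta=\eta q^{-(r+1)}/4$.
\end{proof}

\section{From Rigidity to Templates}\label{sec:templates}

\subsection{Approximation by a Pattern}

We first treat functions with values in the prime field $\F_p\subseteq\F$. All index sets are finite and nonempty.

\begin{lem}\label{lem:bias}
For all $\theta,M$ there is $\beta>0$ with the following property. Let $(f_i)_{i\in I}$ be a $(\theta,M)$-rigid family of functions $\F^n\to\F_p$. Then there are $i_0\in I$, a primitive $p$-th root of unity $\zeta$, a set $I'\subseteq I$ with $|I'|\ge\beta|I|$, and linear forms $\sigma_i$, such that
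$$\Big|\E_x\,\zeta^{f_i(x)-f_{i_0}(x)-\Tr\,\sigma_i(x)}\Big|\ge\beta\qquad\text{for all }i\in I'.$$
\end{lem}

\begin{proof}
Fix $k$ with $p^{-k}\le\theta/2$, and a primitive $p$-th root of unity $\omega$. Choose $u_1,\ldots,u_k\in\F^n$ at random, then choose $(x,v)\sim\nu_{\{u_1,\ldots,u_k\}}$, and put $y_j=x+u_j$. Let $\rho$ be the density of $(y_1,\ldots,y_k,v)$ with respect to the uniform measure, which we also use for inner products. Then $\rho\le M(k)$, and so $\|\rho\|_2^2\le M(k)$. For $\lambda\in\F_p^k$ put
$$\Phi_{i,\lambda}(y_1,\ldots,y_k,v)=\omega^{\sum_j\lambda_jD_vf_i(y_j)}.$$
The average of $\Phi_{i,\lambda}$ over $\lambda$ is the indicator of the event that all $D_vf_i(y_j)$ vanish. By rigidity, $\E_\lambda\langle\Phi_{i,\lambda},\rho\rangle\ge\theta$. So each $i$ has some $\lambda\ne0$ with $|\langle\Phi_{i,\lambda},\rho\rangle|\ge\theta/2$. One such $\lambda$ serves for all $i$ in a set $I_1$ with $|I_1|\ge p^{-k}|I|$. Fix it and drop it from the notation.

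For suitable complex numbers $a_i$ of modulus one, the Cauchy-Schwarz inequality gives
$$\frac{\theta^2}4\le\big|\big\langle\E_{i\in I_1}a_i\Phi_i,\rho\big\rangle\big|^2\le M(k)\,\E_{i,i'\in I_1}|\langle\Phi_i,\Phi_{i'}\rangle|.$$
Put $\eta=\theta^2/(8M(k))$. By averaging, there is $i_0\in I_1$ such that $|\langle\Phi_i,\Phi_{i_0}\rangle|\ge\eta$ for at least $\eta|I_1|$ indices $i$. Let $I'$ be the set of these indices.

Choose $j$ with $\lambda_j\ne0$ and let $\zeta=\omega^{\lambda_j}$. For $i\in I'$ put $\psi=\zeta^{f_i-f_{i_0}}$. For fixed $v$, the average of $\Phi_i\overline{\Phi_{i_0}}$ over $y_1,\ldots,y_k$ is a product of $k$ factors of modulus at most one. Keeping only the $j$-th factor, we get
$$\eta\le\E_v\big|\E_y\psi(y+v)\overline{\psi(y)}\big|\le\Big(\sum_\chi|\widehat\psi(\chi)|^4\Big)^{1/2}\le\max_\chi|\widehat\psi(\chi)|.$$
Every additive character $\chi$ of $\F^n$ has the form $\zeta^{\Tr\,\sigma}$ for a linear form $\sigma$. Take $\beta=p^{-k}\eta$.
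\end{proof}

\begin{lem}[Bogdanov and Viola \cite{BV}]\label{lem:bv}
Let $f:\F^n\to\F_p$ satisfy $|\E_x\zeta^{f(x)}|\ge\beta$ for a primitive $p$-th root of unity $\zeta$. For every $t\ge1$ there is $\Gamma:\F_p^t\to\F_p$ such that
$$\Pr_{x,a_1,\ldots,a_t}\big[f(x)\ne\Gamma(D_{a_1}f(x),\ldots,D_{a_t}f(x))\big]\le\frac{p^2}{4\beta^2t}.$$
\end{lem}

\begin{proof}
Let $\mu=\E_x\zeta^{f(x)}$. For fixed $x$, the average $\frac1t\sum_j\zeta^{D_{a_j}f(x)}$ has mean $\mu\zeta^{-f(x)}$ and variance at most $1/t$. The points $\mu\zeta^{-b}$, for $b\in\F_p$, are at distance at least $4\beta/p$ from each other. Let $\Gamma$ output the $b$ whose point is nearest to the average, and apply Chebyshev's inequality.
\end{proof}

\begin{lem}\label{lem:approx}
For all $e\ge0$, $\eta>0$ and $\theta,M$, there are $s\ge0$ and $\alpha>0$, depending only on these and on $q$, with the following property. Let $(f_i)_{i\in I}$ be a $(\theta,M)$-rigid family of functions $\F^n\to\F$, each annihilated by any $e+1$ derivatives. Then there is a pattern $G$ with $s$ parameters such that, for at least $\alpha|I|$ indices $i$, the function $f_i$ is within distance $\eta$ of an instance of $G$.
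\end{lem}

\begin{proof}
We induct on $e$. If $e=0$, the $f_i$ are constants, and we take the most popular one.

Let $e\ge1$. It is enough to treat $\F_p$-valued families. Indeed, the coordinates of the $f_i$ in a basis of $\F$ over $\F_p$ form $\log_pq$ families that satisfy the hypotheses. We can treat these one after another with accuracy $\eta/\log_pq$, shrinking the index set each time, and combine the patterns using disjoint sets of parameters.

So let the $f_i$ be $\F_p$-valued, and apply Lemma~\ref{lem:bias}. For $i\in I'$, apply Lemma~\ref{lem:bv} to $f_i-f_{i_0}-\Tr\,\sigma_i$, with $t=\lceil p^2/(\beta^2\eta)\rceil$. The error probability is at most $\eta/4$. By averaging, we can fix $a_1,\ldots,a_t$ so that, for at least half of the $i\in I'$, the error probability over $x$ is at most $\eta/2$.

The derivatives of $\Tr\,\sigma_i$ are constants, which we absorb into $\Gamma$. There are only $p^{p^t}$ functions $\Gamma$. So there are a single $\Gamma$ and a set $I''$ with $|I''|\ge\frac12p^{-p^t}|I'|$ such that, for each $i\in I''$,
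\begin{equation}\label{eq:approx}
f_i(x)=f_{i_0}(x)+\Tr\,\sigma_i(x)+\Gamma\big((D_{a_j}f_i(x)-D_{a_j}f_{i_0}(x))_{j\le t}\big)
\end{equation}
outside a set of density at most $\eta/2$. Extend $\Gamma$ arbitrarily to $\F^t$.

Each family $(D_{a_j}f_i)_{i}$ is $(\theta,M')$-rigid, with $M'(k)=M(2k)$, and is annihilated by any $e$ derivatives. Apply the inductive hypothesis for $j=1,\ldots,t$ in turn, with accuracy $\eta/(2t)$, shrinking $I''$ by a constant factor each time. This gives patterns $G_1,\ldots,G_t$ such that, for every remaining $i$ and every $j$, the function $D_{a_j}f_i$ is within distance $\eta/(2t)$ of an instance of $G_j$. By \eqref{eq:approx}, every remaining $f_i$ is within distance $\eta$ of an instance of
$$G(x,\xi_0,\xi^{(1)},\ldots,\xi^{(t)})=f_{i_0}(x)+\Tr\,\xi_0+\Gamma\big((G_j(x,\xi^{(j)})-D_{a_j}f_{i_0}(x))_{j\le t}\big).\qedhere$$
\end{proof}

\subsection{From Patterns to Tight Templates}

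\begin{lem}\label{lem:exact}
There is $\eta=\eta(q,d)>0$ such that the following holds for every pattern $G$ with $s$ parameters. There are $O_s(1)$ templates, each with at most $s$ parameters, such that every $P\in\calP_d(\F^n)$ within distance $\eta$ of an instance of $G$ is an instance of one of them.
\end{lem}

\begin{proof}
Let $\tau=\de/4$, take $k$ and $\eta_0$ from Theorem~\ref{thm:test}, and put $\eta=\min(\de/4,\eta_0q^{-k}/2)$. We induct on $s$. If $s=0$, there is at most one such $P$, and it is a template with no parameters. Let $s\ge1$ and $\dist(P,G_L)\le\eta$. By induction, it suffices to show that either $P$ is an instance of one fixed template, or $L$ obeys one of $O_s(1)$ fixed pins.

\paragraph{Case 1: $G$ is within distance $\tau$ of a template $F$.} If $\dist(G_L,F_L)\le2\tau$, then $\dist(P,F_L)<\de$, and so $P=F_L$. Otherwise Lemma~\ref{lem:pin}, applied to the indicator of $G\ne F$ with deviation $\tau$, shows that $L$ obeys one of $O_s(1)$ pins.

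\paragraph{Case 2: there is no such template.} For $x_0,\ldots,x_k\in\F^n$ and $\xi_0,\ldots,\xi_k\in\F^s$, let $\Psi((x_j)_j,(\xi_j)_j)$ be the indicator of the event that
$$t\mapsto G\Big(x_0+\sum_{j\ge1}t_jx_j,\ \xi_0+\sum_{j\ge1}t_j\xi_j\Big)$$
has degree greater than $d$. By Theorem~\ref{thm:test}, $\Psi$ has mean at least $\eta_0$. If we substitute $\xi_j=L(x_j)$, the displayed function becomes a restriction of $G_L$. It agrees with the corresponding restriction of $P$, except with probability at most $q^k\eta\le\eta_0/2$. So the substitution lowers the mean of $\Psi$ by at least $\eta_0/2$.

Apply Lemma~\ref{lem:pin} on $\F^{n(k+1)}\times\F^{s(k+1)}$. It shows that $(L,\ldots,L)$ obeys one of $O_s(1)$ pins $((\lambda_j)_j,(\sigma_j)_j)$, which means that $\lambda_j\cdot L=\sigma_j$ for all $j$. Some $\lambda_j$ is nonzero, and $L$ obeys the pin $(\lambda_j,\sigma_j)$.
\end{proof}

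\begin{lem}\label{lem:tight}
Let $F$ be a template with $s$ parameters and let $g:\F^n\to\F$. There are $O_s(1)$ templates, all tight for $g$, such that every instance of $F$ in $\calL(g,\de+\gamma'_s/2)$ is an instance of one of them.
\end{lem}

\begin{proof}
We induct on $s$, and may assume that $F$ is not tight. Suppose that $\Delta(F,g)\ge\de+\gamma'_s$. Apply Lemma~\ref{lem:pin} to the indicator of $F(x,\xi)\ne g(x)$, with deviation $\gamma'_s/2$. It shows that the instances in question are instances of $O_s(1)$ templates with $s-1$ parameters.

Otherwise $\lceil m/(q-1)\rceil<s$, where $m$ is the degree of $F$ in $\xi$. Then, after a linear change of parameters, $F$ does not depend on $\xi_s$. This is trivial if $m=0$, and follows from Lemma~\ref{lem:stab}(iii) if $m\ge1$. Deleting $\xi_s$ does not change the set of instances.

In both cases we conclude by induction, since $\gamma'_s\le\gamma'_{s-1}$.
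\end{proof}

\begin{lem}[Structure of lists]\label{lem:structure}
There are $\gamma,\alpha>0$, depending only on $q$ and $d$, such that for every $g:\F^n\to\F$ and every nonempty $\calL\subseteq\calL(g,\de+\gamma)$, at least $\alpha|\calL|$ members of $\calL$ are instances of one template that is tight for $g$.
\end{lem}

\begin{proof}
Take $\theta,M$ from Lemma~\ref{lem:rigid} and $\eta$ from Lemma~\ref{lem:exact}. Let $s$ be given by Lemma~\ref{lem:approx} for these values and $e=d$. All of them depend only on $q$ and $d$. Put $\gamma=\min(\gamma_{r+1}/4,\gamma'_s/2)$.

The family $\calL$ is $(\theta,M)$-rigid by Lemma~\ref{lem:rigid}. By Lemma~\ref{lem:approx}, a constant fraction of its members lie within distance $\eta$ of instances of one pattern with $s$ parameters. By Lemmas~\ref{lem:exact} and~\ref{lem:tight}, these members are instances of $O(1)$ tight templates. Take the most popular one.
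\end{proof}

\section{Proof of Theorems~\ref{THM:main} and~\ref{THM:main2}}\label{sec:proof}

A tight template has at most $r$ parameters, and hence at most $q^{rn}$ instances. So Lemma~\ref{lem:structure} gives the upper bound in Theorem~\ref{THM:main2}. The lower bound is Theorem~\ref{THM:lower}(a) with $\eps=\min(\de,q^{-n})$. It remains to prove the main theorem.

\restate{Theorem \ref{THM:main}}{For all $n\ge1$ and $0<\eps\le\de$, we have $\ell_\F(n,d,\de-\eps)\le C_{q,d}\,\eps^{-\kappa}$.}

Fix $g$ and apply Lemma~\ref{lem:structure} to $\calL=\calL(g,\de-\eps)$. It suffices to show that a tight template $F$ has $O(\eps^{-\kappa})$ instances in $\calL$. Let $s\le r$ be its number of parameters. If $s=0$, there is only one instance.

\paragraph{Case 1: $s=1$, and either $d\le q/2$ or $d\ge q$.} Here $\kappa\ge2$. We have $\Delta(F,g)\ge\de$ by Lemma~\ref{lem:stab}, whereas $\dist(F_L,g)\le\de-\eps$ for $F_L\in\calL$. Apply Lemma~\ref{lem:pin} to the indicator of $F(x,\xi)\ne g(x)$. It shows that $L$ obeys one of at most $q^2/\eps^2$ pins. Since $s=1$, the pin determines $L$.

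\paragraph{Case 2: $s\ge2$, or $s=1$ and $q/2<d\le q-1$.} Here $\kappa=r\ge s$. Write $F(x,\xi)=g_0(x)+R_x(\xi)$ as in Lemma~\ref{lem:stab}. By Lemma~\ref{lem:center}, $g_0$ is a codeword. Let $B=\{x:g(x)\ne g_0(x)\}$, let $\beta$ be its density, and define
$$\Psi(x,\xi)=1[F(x,\xi)=g(x)]-1[F(x,\xi)=g_0(x)].$$
This function vanishes for $x\notin B$. If $F_L\in\calL$ and $F_L\ne g_0$, then $\dist(F_L,g_0)\ge\de$, and so
\begin{equation}\label{eq:gain}
\E_x\Psi(x,L(x))=\dist(F_L,g_0)-\dist(F_L,g)\ge\eps.
\end{equation}
We bound the number of $L$ that satisfy \eqref{eq:gain}. If there is any, then $\beta\ge\eps$.

\begin{clm}\label{clm:mean}
Let $x\in B$ and let $W\subseteq\F^s$ be a flat of positive dimension. The mean of $\Psi(x,\cdot)$ on $W$ is at most $0$. If $\dim W\ge2$ or $s=1$, it is at most $-1/q$.
\end{clm}

\begin{proof}
We have $\Psi(x,\cdot)=-1$ outside the support of $R_x$, so we may assume that $R_x\ne0$. By tightness and Theorem~\ref{thm:dgm}, $R_x$ is supported on a line. On that line it is a polynomial of some degree $b\ge1$ with $b$ distinct roots.

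If $\dim W\ge2$, the mean is at most $2(q-1)/q^2-1\le-1/2$. If $s=1$, then $b=d>q/2$ by Lemma~\ref{lem:center}, and the mean is at most $2(q-d)/q-1\le-1/q$.

Finally, let $W$ be a line. If it is the supporting line, then $R_x$ takes the value $0$ at $b$ of its points, and the value $g(x)-g_0(x)$ at no more than $b$. Any other line meets the support in at most one of its $q\ge2$ points. In both cases the mean is at most $0$.
\end{proof}

We now pin $\Psi$ a total of $s$ times, each time with a pin that $L$ obeys. Pinning preserves \eqref{eq:gain} and the vanishing outside $B$. After each step, the function of the remaining parameters is, for each $x$, the restriction of $\Psi(x,\cdot)$ to a flat. So Claim~\ref{clm:mean} applies throughout.

If at least two parameters remain, or if $s=1$, then the current function has mean at most $-\beta/q$. Lemma~\ref{lem:pin} with deviation $\beta/q$ leaves $O(1/\beta)$ choices for the next pin. At the last step when $s\ge2$, the mean is at most $0$, and Lemma~\ref{lem:pin} with deviation $\eps$ leaves $O(\beta/\eps^2)$ choices.

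The sequence of pins determines $L$. So the number of maps $L$ is $O(1/\beta)$ if $s=1$, and $O(\beta^{2-s}\eps^{-2})$ if $s\ge2$. Since $\beta\ge\eps$, both bounds are $O(\eps^{-s})$, and $s\le\kappa$. This proves Theorem~\ref{THM:main}.\qed

\section{Proof of Theorem~\ref{THM:lower}}

Both constructions are of a standard kind. The list size is always at least $1$, which covers the small values of $k$ excluded below.

\paragraph{Part (a).} Let $k=\min(n,\lfloor\log_q(1/\eps)\rfloor)$, and assume that $k\ge r$. Let $g$ be the indicator of $x_1=\cdots=x_k=0$. Put $b=d-(r-1)(q-1)$, and fix $\pi$ of degree $b$ with $b$ distinct roots in $\F$ and $\pi(0)=1$. For an $r\times(k-r)$ matrix $A$, let
$$y_i=x_i+\sum_{j=1}^{k-r}A_{ij}x_{r+j}\quad(1\le i\le r),\qquad P_A=\pi(y_r)\prod_{i<r}(1-y_i^{q-1}).$$
Then $P_A$ has weight $\de$ and equals $1$ on the support of $g$. So $\dist(P_A,g)=\de-q^{-k}\le\de-\eps$.

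Different matrices give different kernels $\{y_1=\cdots=y_r=0\}$. A function invariant under two of these kernels depends on at most $r-1$ linear forms, so its degree is less than $d$. Hence the $P_A$ are distinct. Their number is $q^{r(k-r)}=\Omega(\min(\eps^{-r},q^{rn}))$.

\paragraph{Part (b).} After an affine change of values, there is $\pi$ of degree $d$ that takes each of the values $0$ and $1$ at $d$ points. Here $\de=1-d/q$. Let $k\le n$ be maximal with $q^{k+1}\le(4\eps)^{-2}$, and assume that $k\ge1$. Let $g$ be a random $\{0,1\}$-valued function of $x_1,\ldots,x_k$.

For a nonzero linear form $\sigma$ in these variables, the number $Z$ of points of $\F^k$ at which $\pi\circ\sigma$ agrees with $g$ is binomial with parameters $N=2dq^{k-1}$ and $1/2$. The Paley-Zygmund inequality for $(2Z-N)^2$, together with symmetry, gives $\Pr[Z\ge N/2+\sqrt N/4]\ge3/32$. On this event,
$$\dist(\pi\circ\sigma,g)\le\de-\tfrac14q^{-(k+1)/2}\le\de-\eps.$$
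Forms that are not proportional give different codewords, and there are at least $q^{k-1}$ pairwise nonproportional forms. So for some $g$ the list has at least $\frac3{32}q^{k-1}=\Omega(\min(\eps^{-2},q^n))$ members.\qed

\section{Open Problems}

When $d\le q/2$ and $(q,d)$ does not split, our bounds leave the exponent of $1/\eps$ between $1$ and $2$. The smallest such case is $q=8$, $d=3$. Is the exponent always an integer?

Our constants depend badly on $q$, so the results do not cover the growing fields of \cite{BL15}. Does the bound $O(\eps^{-2})$ hold for $d<q$ with a constant that depends only on $d$?

Finally, we have not improved the bound $\exp(c_{q,d,\eps}n^{d-e})$ of \cite{BL14} at the larger radii $\de(e)-\eps$ with $e<d$. A version of Lemma~\ref{lem:structure} in which the parameters are replaced by polynomials of degree $d-e$ might give the right dependence on $\eps$ there.

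\end{document}
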